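\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\interior}{\operatorname{int}}
\newcommand{\Ric}{\operatorname{Ric}}
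\newcommand{\pr}{\operatorname{pr}}

\title[Min-max theory in locally polyhedral manifolds]{Min-max theory for free boundary minimal hypersurfaces in locally polyhedral manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every compact locally wedge-shaped manifold $M^{n+1}$, $n\ge2$, contains a min-max free boundary minimal hypersurface, whatever its dimension and wedge angles. The hypersurface is $C^{1,\alpha}$ up to its edge outside a singular set, which has dimension at most $n-5$ on the obtuse part of the edge and at most $n-7$ elsewhere. This extends a theorem of Mazurowski and Wang, who assumed $n+1\le6$ and either acute angles or right angles with a curvature condition. We also allow $M$ to have corners. The bound $n-7$ persists at non-obtuse corners, and in dimension three there are no singular points for any angles.
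\end{abstract}

\maketitle

\section{Introduction}

Min-max theory finds minimal hypersurfaces in spaces where minimizing area gives nothing. The variational construction asks very little of the ambient space, but the regularity theory asks much more. This paper concerns the regularity theory when the ambient boundary has edges and corners.

\subsection{Closed minimal hypersurfaces}
Almgren \cite{Alm} and Pitts \cite{Pitts} proved that a closed manifold $M^{n+1}$ with $3\le n+1\le6$ contains an embedded minimal hypersurface. The dimension restriction came from the curvature estimates of Schoen, Simon and Yau \cite{SSY}. Schoen and Simon \cite{SS} removed it by proving a compactness theorem for stable hypersurfaces, at the price of a singular set of dimension at most $n-7$. Bellettini \cite{Bel} later gave an intrinsic proof of their main estimate by De Giorgi iteration.

\subsection{Free boundary minimal hypersurfaces}
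For compact manifolds with smooth boundary, Li and Zhou \cite{LZ} constructed free boundary minimal hypersurfaces when $3\le n+1\le7$. These are almost properly embedded, meaning that their interior may touch $\bd M$. Bellettini, Li, Parise and Sarnataro \cite{BLPS} recently proved the Schoen--Simon theorem at a smooth free boundary, and so extended the existence theorem to all dimensions.

\subsection{Ambient spaces with edges and corners}
Hildebrandt and Sauvigny studied minimal surfaces in a wedge of $\R^3$; see \cite{HS}. Edelen and Li \cite{EL} proved an Allard-type theorem in locally polyhedral domains. For area minimizers, they bounded the dimension of the singular set by $n-2$ in general, by $n-3$ if all dihedral angles are at most $\pi/2$, and by $n-7$ if all equal $\pi/2$. They expected $n-7$ in the second case too.

Mazurowski and Wang \cite{MW} developed min-max theory in locally wedge-shaped manifolds. They obtained a free boundary minimal hypersurface when $3\le n+1\le6$ and, on each component of the edge, the wedge angle $\theta$ satisfies
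\begin{equation}\label{eq:MW}
\theta<\tfrac\pi2,\qquad\text{or}\qquad \theta\equiv\tfrac\pi2\ \text{ and }\ A_{\bd^+M}(\eta_+,v)=A_{\bd^-M}(\eta_-,v).
\end{equation}
Here $\bd^\pm M$ are the two faces, $\eta_\pm$ are their conormals, and $v$ is any vector tangent to the edge. Condition \eqref{eq:MW} makes the curvature bounded at the edge, which their estimates \cite{MW2} require. Yan's Bernstein theorem in four-dimensional wedges \cite{Yan} also assumes $C^{1,1}$ regularity at the edge. The paper \cite{MW} leaves open dimension seven, weaker angle conditions, and manifolds with corners.

\subsection{Main results}
A \emph{locally polyhedral manifold} $M$ is modelled near each point on a convex polyhedral cone. Its \emph{corner set} $\bd^CM$ consists of the points lying on three or more faces, so $M$ is locally wedge-shaped exactly when $\bd^CM=\emptyset$. A point is \emph{non-obtuse} if any two faces through it meet there at an angle of at most $\pi/2$. This includes all interior points and all smooth boundary points. Our free boundary minimal hypersurfaces (FBMHs) are almost properly embedded, smooth away from their edges, and $C^{1,\alpha}$ up to them. Section \ref{sec:prelim} has the definitions. A set of negative dimension is understood to be empty.

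\begin{theorem}\label{thm:main}
Let $M^{n+1}\subset\R^L$ be a compact locally polyhedral manifold, $n\ge2$. Then $M$ contains a non-empty FBMH $\Sigma$ whose singular set $S=\overline\Sigma\setminus\Sigma$ has these properties:
\begin{itemize}
\item[(i)] the non-obtuse points of $S$ form a set of Hausdorff dimension at most $n-7$;
\item[(ii)] $S\setminus\bd^CM$ has Hausdorff dimension at most $n-5$;
\item[(iii)] $S=\emptyset$ if $n=2$.
\end{itemize}
Moreover, every positive Almgren--Pitts width of $M$ is the area of such a hypersurface, counted with a positive integer multiplicity on each of its finitely many components.
\end{theorem}

In the setting of \cite{MW} this reads as follows.

\begin{corollary}\label{cor:wedge}
Every compact locally wedge-shaped manifold $M^{n+1}$, $n\ge2$, contains a non-empty FBMH $\Sigma$ whose singular set has dimension at most $n-5$ on the obtuse part of the edge and at most $n-7$ elsewhere. In particular, there are no singular points if
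\begin{itemize}
\item $3\le n+1\le5$ and the wedge angles are arbitrary, or
\item $3\le n+1\le7$ and $\theta\le\pi/2$ along the edge.
\end{itemize}
The hypersurface $\Sigma$ is $C^{2,\alpha}$ along any open part of the edge where \eqref{eq:MW} holds.
\end{corollary}

The proof also confirms the expectation of Edelen and Li when the faces and the metric are smooth.

\begin{corollary}\label{cor:min}
If every point of a locally polyhedral manifold $M^{n+1}$ is non-obtuse, then a free boundary area-minimizing integral $n$-current in $M$ is a properly embedded FBMH, with multiplicity, outside a closed set of dimension at most $n-7$.
\end{corollary}

\subsection{Further directions}
We do not know whether $n-5$ can be replaced by $n-7$ at obtuse edges. For this it would suffice to prove Proposition \ref{prop:link}(b) for $m=4,5$. At obtuse corners with $n\ge3$ we have only the trivial bound $\dim\bd^CM\le n-2$.

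\subsection{Outline}
Section \ref{sec:prelim} introduces a class of stable hypersurfaces with small singular set. In Section \ref{sec:sheet} we prove a sheeting theorem for this class. We follow the scheme of \cite{Bel,BLPS}, in which Schoen's inequality for a tilt function drives a De Giorgi iteration. Wang and Zhang \cite{WZ1,WZ2} designed tilt functions for capillary boundaries and for unions of half-hyperplanes. Our task is to find one that obeys a Neumann condition on all faces at once. Since it depends only on the unit normal, no curvature bound at the edge is needed.

In Section \ref{sec:compact} we classify stable cones and deduce a compactness theorem. At an obtuse edge the curvature need not be bounded, which obstructs Simons' argument \cite{Simons}. Instead we apply Bochner's formula to the quotient of a Jacobi field by the first eigenfunction. Such quotients are familiar from spectral gap estimates \cite{SWYY}, and our use of the first power of the gradient resembles Stern's formula \cite{Stern}.

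In Section \ref{sec:minmax} we prove the regularity of the min-max varifold. The usual proof glues successive replacements. We take replacements outside tiny balls around more and more points of the support, and compare densities in the limit. This needs no gluing and no unique continuation. Appendix \ref{app} discusses the min-max construction, which we take from \cite{MW}, and repairs one step in it.

\section{Preliminaries}\label{sec:prelim}

We write $B_r$ for the open ball of radius $r$ about the origin, $\delta$ for the Euclidean metric, and $\pr_P$ for the orthogonal projection onto a subspace $P$. For a unit vector $e$, let $\pi_e=\pr_{e^\perp}$.

\subsection{Polyhedral cones}
A \emph{polyhedral cone} is a set $\Om=H_1\cap\dots\cap H_l\subset\R^{n+1}$ with non-empty interior. Here $l\ge0$, $H_j=\{x\cdot N_j\le0\}$, $|N_j|=1$, and no $H_j$ is redundant. Put $F_j=\bd H_j$. The \emph{strata} of $\Om$ are the relative interiors of its faces of all dimensions, and $T_x\Om$ is the intersection of those $H_j$ with $x\in F_j$.

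We call $\Om$ a \emph{wedge} if $l=2$. We call it \emph{non-obtuse} if $N_i\cdot N_j\le0$ for all $i\ne j$; in that case the $N_j$ are linearly independent. We call it \emph{tame} if it is non-obtuse, or it is a wedge, or $n=2$.

\begin{definition}
For a unit vector $e$, let $\Om_e$ be the intersection of those $H_j$ with $N_j\cdot e=0$, and let $D_e=\Om_e\cap e^\perp$. We call $D_e$ a \emph{flat model} if $D_e\subset\Om$. A \emph{book} is a non-zero finite sum of half-hyperplanes in $\Om$ whose common boundary is an $(n-1)$-dimensional subspace $Y$, the \emph{axis}. The axis lies in every $F_j$.
\end{definition}

If $D_e$ is a flat model, then $D_e=\Om\cap e^\perp=\pi_e(\Om)$.

\begin{lemma}\label{lem:flat}
Let $D_e$ be a flat model.
\begin{itemize}
\item[(i)] Any other flat model $D_{e'}$ meets $D_e$ in a set of dimension $n-1$.
\item[(ii)] If $\Om$ is non-obtuse, then each $N_j$ is perpendicular or parallel to $e$.
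\item[(iii)] If $\Om$ is a wedge, then either $e\perp N_1,N_2$, or $D_e$ is a book.
\end{itemize}
\end{lemma}

\begin{proof}
The maps $(\pi_e\pi_{e'})^k$ send $\Om$ into itself and converge to the projection onto $e^\perp\cap e'^\perp$. The image of $\Om$ under this projection has dimension $n-1$ and lies in both models. This gives (i).

For (ii), suppose $N_k\cdot e\ne0$. Since $D_e\subset H_k$, Farkas' lemma gives $\pi_eN_k=\sum a_jN_j$ with $a_j\ge0$, summed over the $N_j$ perpendicular to $e$. Hence $|\pi_eN_k|^2=\sum a_jN_j\cdot N_k\le0$.

In (iii), if the first alternative fails then $D_e$ is a half-hyperplane, because a wedge contains no hyperplane.
\end{proof}

\subsection{Locally polyhedral manifolds and FBMHs}
A compact set $M\subset\R^L$ is a \emph{locally polyhedral} $(n+1)$-manifold if, near each of its points, a smooth diffeomorphism of $\R^L$ carries it onto a neighbourhood of $0$ in $\Om\times\{0\}$ for some polyhedral cone $\Om$. In such a \emph{local model}, $M$ becomes $\Om\cap U$, with a smooth metric $g$ on an open set $U\subset\R^{n+1}$. When working near a point $x$, we make an affine change of coordinates so that $x=0$ and $g(0)=\delta$. Angles, tameness and flat models at $x$ refer to $T_x\Om$ in these coordinates.

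\begin{definition}\label{def:FBMH}
A set $\Sigma\subset M$ is an (almost properly embedded) \emph{FBMH} if near each of its points it has the form $\widetilde\Sigma\cap\bigcap_{j\in J}H_j$ in a local model. Here $J$ is a set of indices, $\widetilde\Sigma$ is an embedded $C^{1,\alpha}$ hypersurface without boundary for some $\alpha>0$, and:
\begin{itemize}
\item[(a)] for $j\in J$, the unit normal $\nu$ is tangent to $F_j$ along $\bd_j\Sigma:=\Sigma\cap F_j$;
\item[(b)] away from its \emph{edge} $\bd^E\Sigma:=\bigcup_{i\ne j}\bd_i\Sigma\cap\bd_j\Sigma$, the hypersurface $\Sigma$ is minimal and smooth up to its boundary.
\end{itemize}
It is \emph{properly embedded} if $J$ always contains all the faces through the point.
\end{definition}

In a locally wedge-shaped manifold, such a $\Sigma$ is a $C^{1,\alpha}$-to-edge almost properly embedded FBMH in the sense of \cite{MW}. The tangent cone of $\Sigma$ at each point is the flat model $D_\nu$. We write $A$ for the shape operator and $\eta$ for the outward conormal. A point in the support of a varifold is \emph{regular} if nearby the varifold is an integer multiple of an FBMH, and \emph{singular} otherwise.

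We need the following local result.

\begin{theorem}[{\cite[Theorem 2.17 and Appendix C]{MW}}]\label{thm:C2}
An FBMH is $C^{2,\alpha}$, for some $\alpha>0$, near any point around which $M$ is locally wedge-shaped and satisfies \eqref{eq:MW}. This applies in particular to Euclidean wedges of angle at most $\pi/2$.
\end{theorem}

\subsection{Stationary varifolds with free boundary}\label{ss:stat}
A vector field is \emph{tangential} if it is tangent to $F_j$ along $F_j\cap\Om$ for every $j$. An $n$-varifold $V$ supported in $\Om$ is \emph{stationary} if its first variation vanishes on all compactly supported tangential fields. The constants below are locally uniform, and remain so along smoothly convergent sequences of metrics.

If $\Om\cap B_r(x)$ is a cone about $x$, then radial fields centred at $x$ are tangential in $B_r(x)$. The usual computation \cite[\S17]{Simon} then shows that
\begin{equation}\label{eq:mono}
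e^{Cr}r^{-n}\|V\|(B_r(x))\quad\text{is non-decreasing}
\end{equation}
for such $r\le r_0$. So the density $\Theta(V,x)$ exists. It is jointly upper semicontinuous in $V$ and $x$, provided $x$ stays in one stratum. At every point $x$ we also have
\begin{equation}\label{eq:quasi}
s^{-n}\|V\|(B_s(x))\le Cr^{-n}\|V\|(B_r(x)),\qquad 0<s<r\le r_0 .
\end{equation}
This follows by induction on the dimension of the stratum of $x$. If $R$ is the largest radius for which $\Om\cap B_R(x)$ is a cone about $x$, then a lower stratum contains a point $x'$ with $|x-x'|\le CR$. Use \eqref{eq:mono} for radii below $R$, inclusion of balls for radii comparable to $R$, and the inductive hypothesis at $x'$ for larger radii.

By \eqref{eq:quasi}, stationary varifolds satisfy $\|V\|(B_r(x))\le Cr^n$. Integral ones also satisfy $\|V\|(B_r(x))\ge cr^n$ for $x\in\spt\|V\|$. Hence, when stationary integral varifolds converge, their supports converge locally in the Hausdorff sense.

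An integral tangent varifold $\bC$ at $x$ is a stationary cone in $T_x\Om$, since the proof in \cite[\S19]{Simon} uses only radial fields. Its \emph{spine} is the subspace of translations preserving both $\bC$ and $T_x\Om$. Suppose all tangent varifolds of $V$ are integral. Then Almgren's stratification theorem \cite{White}, applied in each stratum, gives
\begin{equation}\label{eq:strat}
\dim\{x\in\spt\|V\|:\text{every tangent cone at $x$ has spine of dimension}\le k\}\le k .
\end{equation}

We use the Riemannian form of the Edelen--Li theorem, which extends results of Allard \cite{All} and Gr\"uter--Jost \cite{GJ}.

\begin{theorem}[{\cite[Theorem 1.1]{EL}}]\label{thm:EL}
Let $g_i\to\delta$ smoothly. Let $V_i$ be stationary integral varifolds in $(\Om_e\cap B_1,g_i)$ with no mass on $\bd\Om_e$, and suppose $V_i\to|D_e|$. Then for large $i$, the set $\spt\|V_i\|\cap B_{1/2}$ is a $C^{1,\alpha}$ graph over $D_e$, and its $C^{1,\alpha}$ norm tends to $0$. Here $\alpha=\alpha(\Om_e)>0$.
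\end{theorem}

A Lipschitz graph over $D_e$ that is stationary in $\Om_e$ solves the minimal surface equation weakly, with the conormal boundary condition. We call it a \emph{minimal graph}. A $C^{1,\alpha}$ minimal graph is smooth away from the edges of $D_e$, with Schauder estimates. After a bi-Lipschitz flattening and an even reflection, the De Giorgi--Nash--Moser theory applies to linear conormal problems up to the whole boundary. Applied to a difference of solutions, it gives the \emph{strong maximum principle}: two ordered minimal graphs over a connected set are disjoint or equal.

\subsection{Stable hypersurfaces with small singular set}

\begin{definition}\label{def:S}
Let $\sS(U,g)$ be the class of stationary varifolds $V=\vartheta|\Sigma|$ in $(\Om\cap U,g)$ with the following properties.
\begin{itemize}
\item[(S1)] There is a relatively closed, countably $(n-2)$-rectifiable set $Z\subset U$ such that $\Sigma\subset\Om$ is a smooth embedded hypersurface with boundary, relatively closed in $U\setminus Z$. The multiplicity $\vartheta$ is a locally constant positive integer.
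\item[(S2)] $\Sigma$ is minimal. Its boundary is a disjoint union of open pieces $\bd_j\Sigma\subset F_j$, and on $\bd_j\Sigma$ the conormal $\eta$ is the outward unit normal of $H_j$.
\item[(S3)] For every compactly supported Lipschitz function $\psi$ on $\Sigma$,
\[
\int_\Sigma(|A|^2+\Ric(\nu,\nu))\psi^2+\sum_j\int_{\bd_j\Sigma}A_{F_j}(\nu,\nu)\psi^2\le\int_\Sigma|\nabla\psi|^2,
\]
where $A_{F_j}$ is the second fundamental form of $F_j$, positive if $H_j$ is convex.
\end{itemize}
\end{definition}

Countable rectifiability allows an $\mH^{n-2}$-null exceptional set. Note that $Z$ may contain the edge of an FBMH, as well as the whole corner set.

Near a compact part of $Z$ there are Lipschitz cutoffs $0\le\zeta_k\le1$ such that
\begin{equation}\label{eq:cap}
\zeta_k=0\text{ near }Z,\qquad \zeta_k\to1\text{ off }Z,\qquad \int|D\zeta_k|^2\,d\|V\|\to0 .
\end{equation}
Indeed, the $r$-neighbourhood of a Lipschitz image of an $(n-2)$-cube has mass $O(r^2)$, so it has logarithmic cutoffs of arbitrarily small energy. An $\mH^{n-2}$-null set is covered by balls with $\sum r_a^{n-2}$ small, and we use linear cutoffs on these. Choose the energies to have small sum, pass to a finite subcover, and take the minimum. It follows from \eqref{eq:cap} that any union of components of $\Sigma$ is stationary.

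A constant field $X$ with $-X\in\interior\Om$ satisfies $g(X,\eta)\ge c>0$ on $\bd\Sigma$. For compactly supported $\psi\ge0$, the divergence theorem for $\psi X$ gives
\begin{equation}\label{eq:trace}
\int_{\bd\Sigma}\psi\le C\int_\Sigma(|\nabla\psi|+\psi).
\end{equation}
The Euclidean mean curvature of $\Sigma$ is at most $C(1+|A|)$. So \eqref{eq:trace} and the Michael--Simon inequality \cite[\S18]{Simon} give
\begin{equation}\label{eq:sob}
\|\psi\|_{L^{n/(n-1)}(\Sigma)}\le C\int_\Sigma\big(|\nabla\psi|+(1+|A|)\psi\big).
\end{equation}
By \eqref{eq:cap}, both \eqref{eq:trace} and (S3) extend to Lipschitz functions with compact support in $U$. They hold on each component, hence also with the weight $\vartheta$. Thus $\int_{\bd\Sigma}\vartheta$ and $\int_\Sigma\vartheta|A|^2$ are locally bounded in terms of the mass, and so is the full Euclidean first variation. By Allard's compactness theorem \cite{All}, limits of varifolds in $\sS$ are integral. They are also stationary.

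\section{The sheeting theorem}\label{sec:sheet}

\begin{theorem}\label{thm:sheet}
Let $g_i\to\delta$ smoothly, and let $V_i\in\sS(B_2,g_i)$ converge to $\bC$. Assume that $\bC$ is a book, or that $\Om$ is tame and $\bC$ is a positive multiple of a flat model. Then $\bC$ is a multiple of a flat model $D_e$. For large $i$, the varifold $V_i$ is in $B_{1/4}$ a sum of disjoint minimal graphs over $D_e$ with integer multiplicities, and their $C^{1,\alpha}$ norms tend to $0$.
\end{theorem}

Throughout this section, $\cE\subset S^n$ is the finite set of unit normals of $\bC$, taken with both signs.

\subsection{Tilt functions}
Let $G$ be a function on $S^n$, let $\xi\in S^n$, and let $A$ be a trace-free symmetric map of $\xi^\perp$. Set
\[
\cL_G(\xi,A)=\sum_k\nabla^2G(Ae_k,Ae_k)+G|A|^2,
\]
where $\{e_k\}$ is an orthonormal basis of $\xi^\perp$. On a Euclidean minimal hypersurface, $(\Delta+|A|^2)G(\nu)=\cL_G(\nu,A)$.

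\begin{lemma}\label{lem:G}
Given $\rho>0$, there are vectors $X_1,\dots,X_q$ and a smooth function $\Phi$ such that $G(\xi)=\Phi(\xi\cdot X_1,\dots,\xi\cdot X_q)$ is even on $\R^{n+1}$ and:
\begin{itemize}
\item[(a)] $G<0$ on $\cE$, and $G>0$ at the points of $S^n$ at distance at least $\rho$ from $\cE$;
\item[(b)] $\cL_G(\xi,A)\ge c|A|^2$ for some $c>0$ and all $\xi$ and $A$;
\item[(c)] if $X_a\cdot N_j\ne0$, then $\bd_a\Phi$ vanishes for all $\xi$ near $S^n\cap F_j$.
\end{itemize}
\end{lemma}

\begin{proof}
For a subspace $P$ and $\sigma>0$, put $Q(\xi)=|\pr_P\xi|^2+\sigma^2|\xi|^2$ and $s_P=\sqrt Q$. By homogeneity, the form $\nabla^2s_P+s_P\delta$ on $\xi^\perp$ is the Euclidean Hessian
\[
D^2s_P(v,v)=s_P^{-3}\big(Q(v)Q(\xi)-Q(v,\xi)^2\big).
\]
A subspace $P'\subset P\cap\xi^\perp$ is $Q$-orthogonal to $P'^\perp$, which contains $\xi$. So Cauchy--Schwarz gives $D^2s_P(v,v)\ge Q(\pr_{P'}v)/s_P\ge|\pr_{P'}v|^2$. Therefore, for every $\sigma$,
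\begin{equation}\label{eq:s}
\cL_{s_P}(\xi,A)\ge|\pr_{P'}A|^2 .
\end{equation}
On $S^n$ we have $s_P=(|\pr_P\xi|^2+\sigma^2)^{1/2}$, and we use this expression when forming $\Phi$. By Lemma \ref{lem:flat}, one of the following cases occurs.

\medskip
{\bf Case 1.} \emph{$\cE=\{\pm e\}$, and each $N_j$ is perpendicular or parallel to $e$.}

Let $s=s_{e^\perp}=(1+\sigma^2-t^2)^{1/2}$, where $t=\xi\cdot e$. Since $A$ is trace-free, $|Av|^2\le\frac{n-1}n|A|^2$ for unit vectors $v$. So \eqref{eq:s} gives $\cL_s\ge|A|^2/n$, which is a form of Schoen's inequality \cite{SS}. Also $|\nabla s|^2\le t^2=1+\sigma^2-s^2$.

Choose a smooth concave function $\Psi$ that equals $s$ for $s\le\frac12$, is constant near $\sqrt{1+\sigma^2}$, and satisfies $|\Psi''|(1+\sigma^2-s^2)\le\sigma$. This is possible because $(1+\sigma^2-s^2)^{-1}$ is not integrable up to $\sqrt{1+\sigma^2}$. Then $0\le\Psi'\le1$ and $\Psi-s\Psi'\ge\frac12(1-\Psi')$. For $G=\Psi(s)-2\sigma$ we obtain
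\[
\cL_G=\Psi'\cL_s+(\Psi-s\Psi'-2\sigma)|A|^2+\Psi''|A\nabla s|^2\ge\big(\tfrac1n-3\sigma\big)|A|^2 .
\]
Thus (a) and (b) hold for small $\sigma$. Since $G$ is a function of $t$ that is constant near $t=0$, (c) holds too.

\medskip
{\bf Case 2.} \emph{$\bC$ is a book with axis $Y$, or $n=2$.}

Shrink $\rho$ so that the closed $\rho$-caps about the points $e\in\cE$ are disjoint, and so that the cap about $e$ misses $F_j$ unless $e\in F_j$. Let $0\le\chi\le1$ be smooth, with $\chi(t)=0$ for $t\le\cos\rho$ and $\chi(t)=1$ for $t\ge\cos(\rho/2)$. Set
\[
h_0(\xi)=1+\sum_{e\in\cE}f(\xi\cdot e),\qquad f(t)=\frac{\chi(t)}{|\log\eps|}\log\Big(\frac{1-t}{1+t}+\eps\Big).
\]
Then $h_0\ge0$ on $S^n$, $h_0=0$ on $\cE$, and $h_0=1$ outside the caps.

We claim that for small $\eps$ we have $\Delta_{S^2}h_0+2h_0>0$ on every great $2$-sphere containing $\cE$. In the $\rho/2$-caps this holds because $\frac{1-t}{1+t}=|z|^2$ in a stereographic coordinate, and $\log(|z|^2+\eps)$ has positive Laplacian. Outside these caps, $h_0\to1$ in $C^2$ as $\eps\to0$. Fix $\eps$, and fix $\kappa\in(0,1)$ so small that $h=h_0-\kappa$ satisfies the same strict inequality.

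If $A$ is trace-free and supported on the tangent plane of such a $2$-sphere, then $A^2$ is $\frac12|A|^2$ times the projection onto that plane. Hence
\begin{equation}\label{eq:2d}
\cL_h(\xi,A)=\tfrac12|A|^2(\Delta_{S^2}h+2h)>0\qquad\text{if }A\ne0.
\end{equation}
For $n=2$ we can therefore take $G=h$.

For a book with $n\ge3$, consider the compact set of triples $(\xi,P',A)$ with $|A|=1$ and $P'\subset Y\cap\xi^\perp$ of dimension $n-2$. The $2$-sphere $S^n\cap P'^\perp$ contains $\xi$ and $\cE$. So \eqref{eq:2d} applies whenever $\pr_{P'}A=0$. By compactness there is $\Lambda>0$ with $\cL_h+\Lambda|\pr_{P'}A|^2>0$ for all triples. Take $G=h+\Lambda s_Y$ with $\sigma<\kappa/\Lambda$. Then (a) is clear, and (b) follows from \eqref{eq:s}. The vectors $X_a$ are the points of $\cE$ and an orthonormal basis of $Y$, so (c) follows from the choice of $\rho$.
\end{proof}

\subsection{The tilt estimate}

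\begin{proposition}\label{prop:tilt}
In Theorem \ref{thm:sheet}, write $V_i=\vartheta_i|\Sigma_i|$. Then $\sup_{\Sigma_i\cap B_1}\dist(\nu,\cE)\to0$.
\end{proposition}

\begin{proof}
Fix $\rho$ and take $G$ from Lemma \ref{lem:G}. We work on $\Sigma=\Sigma_i$ inside $B_{3/2}$, with constants independent of $i$. Regard the $X_a$ as constant vector fields, and set $t_a=g_i(\nu,X_a)$ and $w=\Phi(t_1,\dots,t_q)$. Since $G$ is even, $w$ does not depend on the sign of $\nu$. Minimality and the Codazzi equation give
\[
\nabla t_a=AX_a^\top+O(1),\qquad \Delta t_a=-|A|^2t_a+O(1+|A|).
\]
If $X_a\cdot N_j=0$, then $X_a^\top$ is tangent to $\bd_j\Sigma$ along $\bd_j\Sigma$. Differentiating $g_i(\nu,\eta)=0$ in this direction gives $g_i(AX_a^\top,\eta)=O(1)$, so $\bd_\eta t_a=O(1)$ there. The remaining $t_a$ do not contribute to $\bd_\eta w$, by Lemma \ref{lem:G}(c). Using Lemma \ref{lem:G}(b) and $g_i\to\delta$, we get for large $i$
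\begin{equation}\label{eq:w}
\Delta w+|A|^2w\ge c|A|^2-C,\qquad |\nabla w|\le C(1+|A|),\qquad |\bd_\eta w|\le C .
\end{equation}

Let $-1\le k<0$ and $w_k=(w-k)_+$. Let $\varphi\ge0$ be Lipschitz with compact support in $B_{3/2}\setminus Z$. Put $\psi=w_k\varphi$ in (S3) and integrate by parts. This gives
\[
\int_\Sigma w_k\varphi^2\big(\Delta w+|A|^2(w-k)\big)\le\int_\Sigma w_k^2\big(|\nabla\varphi|^2+C\varphi^2\big)+C\int_{\bd\Sigma}w_k\varphi^2 .
\]
Since $k<0$, \eqref{eq:w} and \eqref{eq:trace} yield
\begin{equation}\label{eq:cacc}
\int_\Sigma w_k(1+|A|)^2\varphi^2\le C\int_{\{w>k\}}\big(|\nabla\varphi|^2+(1+|A|)\varphi^2\big).
\end{equation}
From \eqref{eq:sob} and \eqref{eq:w} we also have
\begin{equation}\label{eq:sob2}
\|w_k\varphi\|_{L^{n/(n-1)}}\le C\int_{\{w>k\}}\big(|\nabla\varphi|+(1+|A|)\varphi\big).
\end{equation}
By \eqref{eq:cap}, both inequalities remain true when the support of $\varphi$ meets $Z$.

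Choose $\lambda\in(0,\frac12)$ with $G<-3\lambda$ on $\cE$. For $j\ge0$ define
\[
k_j=-\lambda-2^{-j}\lambda,\quad r_j=1+2^{-j-1},\quad E_j=\{w>k_j\}\cap B_{r_j},\quad y_j=\int_{E_j}(1+|A|).
\]
On $E_{j+1}$ we have $w_{k_j}\ge2^{-j-1}\lambda$. Take $k=k_j$, and let $\varphi$ be a cutoff between $B_{r_{j+1}}$ and $B_{r_j}$. Then \eqref{eq:cacc} and \eqref{eq:sob2} give
\[
\int_{E_{j+1}}(1+|A|)^2\le C8^jy_j,\qquad \mH^n(E_{j+1})\le(C4^jy_j)^{n/(n-1)} .
\]
By Cauchy--Schwarz, $y_{j+1}\le C^{j+1}y_j^{1+1/(2n-2)}$. Hence $y_j\to0$ if $y_0$ is small enough.

Now $y_0\le C\mH^n(E_0)^{1/2}$, because $\int|A|^2$ is bounded. The tangent planes at points of $E_0$ stay a definite distance from those of $\bC$, so varifold convergence gives $\mH^n(E_0)\to0$ as $i\to\infty$. Therefore $w\le-\lambda$ on $\Sigma_i\cap B_1$ for large $i$. The result follows from Lemma \ref{lem:G}(a), since $\rho$ was arbitrary.
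\end{proof}

\subsection{Decomposition into graphs}

\begin{proof}[Proof of Theorem \ref{thm:sheet}]
By Proposition \ref{prop:tilt}, $\Sigma_i\cap B_1$ splits into disjoint open and closed parts $\Sigma_i^e$, one for each pair $\pm e\in\cE$, on which $\pm\nu$ is uniformly close to $e$. If $N_j\cdot e\ne0$, then $\Sigma_i^e$ contains no point of $\bd_j\Sigma_i$. So its boundary lies on the faces of $\Om_e$.

\medskip
{\bf Step 1.} \emph{Each part is a union of graphs.}

With its multiplicities, $\Sigma_i^e$ is stationary and converges to the part of $\bC$ in $e^\perp$. By convergence of supports, $|x\cdot e|\to0$ uniformly on $\Sigma_i^e\cap B_{7/8}$. Let
\[
K=\{|\pi_ex|<\tfrac34,\ |x\cdot e|\le\tfrac14\},\qquad Z'=\pi_e(Z_i\cap K),\qquad D'=(D_e\cap B_{3/4})\setminus Z'.
\]
The set $Z'$ is relatively closed and $\mH^{n-1}$-null, so $D'$ is connected.

Over $D'$, the restriction of $\pi_e$ to $\Sigma_i^e\cap K$ is proper. Locally, $\Sigma_i^e$ is a graph over an open subset of $e^\perp$, or of $e^\perp\cap H_j$ with $N_j\perp e$. This subset lies in $D_e$, so it is open in $D_e$. Hence $\pi_e$ is a finite covering of $D'$. Ordering its sheets by height gives smooth functions $u_1<\dots<u_q$ on $D'$, with $q\ge1$. They tend to $0$ uniformly, together with their gradients.

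Since $\mH^{n-1}(Z')=0$, each $u_a$ extends to a Lipschitz function on the convex set $D_e\cap B_{3/4}$. For the same reason, a cutoff argument shows that its graph is stationary in $\Om_e$. By Theorem \ref{thm:EL}, $u_a\to0$ in $C^{1,\alpha}(D_e\cap B_{1/3})$. The strong maximum principle shows that the graphs are disjoint. They lie in $\Om$, so $D_e$ is a flat model. The multiplicity is constant on each graph because $D'$ is connected.

\medskip
{\bf Step 2.} \emph{There is only one part.}

Otherwise $\bC$ is a book with axis $Y$, and $\cE$ contains independent vectors $e,e'\in Y^\perp$. Choose corresponding graph functions $u,u'$. Define $P(x)=\pi_ex+u(\pi_ex)e$, and define $P'$ in the same way. These maps send $\Om\cap B_{1/4}$ into $\Om$, preserve $\pr_Y$, and are $C^1$ close to $\pi_e$ and $\pi_{e'}$. On the plane $Y^\perp$, the map $\pi_e\pi_{e'}$ has norm $|e\cdot e'|<1$. So for large $i$ and every $y\in Y\cap B_{1/8}$, the map $PP'$ is a contraction of
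\[
\{x\in\Om:\ \pr_Yx=y,\ |x-y|\le\tfrac18\}.
\]
Let $x$ be its fixed point. Then $P'x-x$ is a multiple of both $e'$ and $e$, so it vanishes, and $x$ lies on both graphs. Thus the graphs meet in a set of positive $\mH^{n-1}$-measure. But the closures of $\Sigma_i^e$ and $\Sigma_i^{e'}$ in $B_1$ meet only in $Z_i$. This is a contradiction.
\end{proof}

\section{Compactness for stable FBMHs}\label{sec:compact}

\subsection{Stable cones}

\begin{proposition}\label{prop:link}
Let $\Om\subset\R^{m+2}$ be a polyhedral cone, $m\ge2$. Let $\Gamma\subset S^{m+1}$ be compact and connected, and suppose the cone over $\Gamma$, minus its vertex, is an FBMH in $(\Om,\delta)$. Assume that
\begin{equation}\label{eq:link}
\int_\Gamma|A|^2\psi^2\le\int_\Gamma|\nabla\psi|^2+\frac{(m-1)^2}4\int_\Gamma\psi^2
\end{equation}
for all Lipschitz $\psi$ vanishing near $\bd^E\Gamma$. Then $A\equiv0$ if either
\begin{itemize}
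\item[(a)] $\Om$ is non-obtuse and $m\le5$, or
\item[(b)] $\Om$ is a wedge and $m\le3$.
\end{itemize}
\end{proposition}

\begin{proof}
Suppose $A\not\equiv0$. By analyticity, $A\ne0$ on a dense subset of $\Gamma$. The edge has codimension two, so the test functions above are dense in $W^{1,2}(\Gamma)$. Away from the edge, $\Gamma$ extends smoothly across its boundary by reflection. Solutions of the Neumann problems below extend evenly, so $\bd\Gamma$ contributes no boundary terms.

\medskip
{\bf Step 1.} \emph{The first eigenfunction.}

Near any $x_0\in\Gamma$, the function $f_0=\nu\cdot\nu(x_0)$ is H\"older continuous and satisfies $\Delta f_0=-|A|^2f_0$ and $\bd_\eta f_0=0$. On a neighbourhood where $f_0\ge1-\eps$, the positive function $h=f_0-1+2\eps$ satisfies $-\Delta h\ge\frac{1-\eps}{2\eps}|A|^2h$. Testing with $\psi^2/h$ gives $\int|A|^2\psi^2\le\frac{2\eps}{1-\eps}\int|\nabla\psi|^2$ for $\psi$ supported there. By a partition of unity, for every $\eps>0$,
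\begin{equation}\label{eq:form}
\int_\Gamma|A|^2\psi^2\le\eps\int_\Gamma|\nabla\psi|^2+C_\eps\int_\Gamma\psi^2,\qquad\psi\in W^{1,2}(\Gamma).
\end{equation}
Hence the supremum $\mu$ of $\int(|A|^2\psi^2-|\nabla\psi|^2)\big/\int\psi^2$ is attained by some $\phi\ge0$. Using $\psi=1$ and \eqref{eq:link}, we get
\begin{equation}\label{eq:phi}
\Delta\phi=(\mu-|A|^2)\phi,\qquad\bd_\eta\phi=0,\qquad0<\mu\le\tfrac14(m-1)^2 .
\end{equation}
Locally $\phi/f_0\in W^{1,2}$, by \eqref{eq:form}. It solves $\Div(f_0^2\nabla(\phi/f_0))=\mu f_0^2(\phi/f_0)$ weakly, with the conormal condition. By De Giorgi--Nash--Moser, $\phi$ is H\"older continuous and positive on all of $\Gamma$. Finally, \eqref{eq:form} and Caccioppoli's inequality give, uniformly in $x$ as $r\to0$,
\begin{equation}\label{eq:morrey}
\int_{\Gamma\cap B_r(x)}|A|^2=o(r^{m-2}),\qquad\int_{\Gamma\cap B_r(x)}|\nabla\phi|^2=O(r^{m-2}).
\end{equation}

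\medskip
{\bf Step 2.} \emph{Proof of (a).}

Suppose $\nu(x)=\pm N_j$ at some $x\in\Gamma\cap F_j$. Near $x$ the cone is then a minimal graph over a part of $F_j$, lying on one side of $F_j$. The strong maximum principle makes it flat there, which we have excluded. So by Lemma \ref{lem:flat}(ii), $\nu$ is tangent to every face through each point. In particular, $\Gamma$ is transversal to every stratum.

Let $F_I=\bigcap_{j\in I}F_j$, and let $\Gamma_3$ be the union of the sets $\Gamma\cap F_I$ with $|I|\ge3$. By Theorem \ref{thm:C2}, $|A|$ is locally bounded on $\Gamma\setminus\Gamma_3$. Simons' inequality \cite{Simons} states that $\Delta|A|\ge(m-|A|^2)|A|$ weakly on the smooth part. By Caccioppoli's inequality and logarithmic cutoffs, $|A|\in W^{1,2}_{\rm loc}(\Gamma\setminus\Gamma_3)$, and the inequality holds weakly on $\Gamma\setminus\Gamma_3$.

Let $\zeta\ge0$ be a smooth ambient function that vanishes near $\Gamma_3$ and has $\bd_\eta\zeta=0$. Test Simons' inequality with $\phi\zeta$ and \eqref{eq:phi} with $|A|\zeta$, and subtract:
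\begin{equation}\label{eq:pair}
(m-\mu)\int|A|\phi\zeta\le\int\big(|A|\nabla\phi-\phi\nabla|A|\big)\cdot\nabla\zeta=\int|A|\big(2\nabla\phi\cdot\nabla\zeta+\phi\Delta\zeta\big).
\end{equation}
Take a smooth $\chi\ge0$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. For a large fixed $\Lambda$, set
\[
\zeta(x)=\prod_{|I|\ge3}\chi\Big(\frac{\dist(x,F_I)}{\Lambda^{|I|}r}\Big).
\]
We check that $\bd_\eta\zeta=0$ at $x\in F_j$. The factors with $j\in I$ are symmetric across $F_j$. If a factor with $j\notin I$ is not constant near $x$, then $\dist(x,F_{I\cup\{j\}})\le C\dist(x,F_I)<\Lambda^{|I|+1}r$, so $\zeta$ vanishes near $x$.

By minimality, $|\nabla\zeta|\le Cr^{-1}$ and $|\Delta\zeta|\le Cr^{-2}$. By transversality, $\Gamma\cap\{\zeta\ne1\}$ is covered by $O(r^{3-m})$ balls of radius $r$. This set therefore has volume $O(r^3)$, and by \eqref{eq:morrey} the integrals of $|A|^2$ and $|\nabla\phi|^2$ over it are $o(r)$ and $O(r)$. By Cauchy--Schwarz, the right side of \eqref{eq:pair} tends to $0$ with $r$. Thus $m\le\mu\le\frac14(m-1)^2$, which is false for $2\le m\le5$.

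\medskip
{\bf Step 3.} \emph{A Lipschitz quotient in case (b).}

If $\bd^E\Gamma=\emptyset$, then \eqref{eq:pair} holds with $\zeta=1$ and gives the same contradiction. So fix $x_0\in\bd^E\Gamma$. Pass to the two-sided double cover if necessary, and lift $\phi$. Since $\nu(x_0)$ is tangent to both faces, $f_0$ is a Neumann Jacobi field on all of $\Gamma$. The quotient $v=f_0/\phi$ is a bounded $W^{1,2}$ solution of
\begin{equation}\label{eq:v}
\Div(\phi^2\nabla v)=-\mu\phi^2v,\qquad\bd_\eta v=0 .
\end{equation}
It is not constant, since $\mu>0$ and $v(x_0)\ne0$.

We claim that $|\nabla v|$ is bounded. Flatten $\Gamma$ by a $C^{1,\alpha}$ chart centred at any edge point. Then \eqref{eq:v} becomes a conormal problem in a wedge $D\subset\R^m$ of angle $\theta<\pi$. Its right side is bounded, and its coefficients are $C^{0,\beta}$ and may be taken equal to the identity at $0$. By separation of variables, the homogeneous Neumann harmonic functions on $D$ have degrees $j\pi/\theta+k$, with integers $j,k\ge0$. Those of degree less than $1+\gamma$, where $\gamma=\min(1,\pi/\theta-1)>0$, are affine functions of the edge variables.

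Let $N(r)$ be the $L^2$ mean of $|Dv|$ on $D\cap B_r$. Let $E(r)$ be the least $L^2$ mean of $|Dv-q|$ over constant vectors $q$ parallel to the edge. Comparing $v$ with its harmonic replacement gives, for $\rho<\frac12$,
\[
E(\rho r)\le C\rho^\gamma E(r)+C_\rho r^\beta(1+N(r)),\qquad N(\rho r)\le N(r)+C_\rho E(r).
\]
Fix $\rho$ with $C\rho^\gamma\le\frac12$, and sum over the radii $\rho^kr_0$ with $r_0$ small. This bounds $N(r)$ uniformly in $r$ and in the edge point. Schauder estimates on balls that avoid the edge now prove the claim.

\medskip
{\bf Step 4.} \emph{Proof of (b).}

Let $p=|\nabla v|$. On $\{p>0\}$ put $\bt=\nabla v/p$ and
\[
b=\Delta v+\mu v=-2p\,\bd_\bt\phi/\phi,\qquad H=p\Div\bt=\Delta v-\bd_\bt p .
\]
The function $H$ is the trace of $\nabla^2v$ on $\bt^\perp$, which has dimension at most $2$. Writing $\nabla^\perp p$ for the part of $\nabla p$ in $\bt^\perp$, we therefore have
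\[
|\nabla^2v|^2-|\nabla p|^2\ge|\nabla^\perp p|^2+\tfrac12H^2 .
\]
The Gauss equation gives $\Ric_\Gamma\ge m-1-\frac{m-1}m|A|^2$. So Bochner's formula yields
\[
\Delta p\ge\frac1p\Big(|\nabla^\perp p|^2+\frac{H^2}2\Big)+\bd_\bt b-\mu p+\Big(m-1-\frac{m-1}m|A|^2\Big)p .
\]
Consider the vector field $W=\phi\nabla p-p\nabla\phi-\phi b\,\bt$. Using \eqref{eq:phi}, we compute
\[
\phi^{-1}\Div W=\Delta p-(\mu-|A|^2)p-\bd_\bt b+\frac{b^2}{2p}-\frac{bH}p .
\]
We have $b-H=\bd_\bt p+\mu v$, and $m-1-2\mu\ge\frac12(m-1)(3-m)\ge0$. The last two displays therefore give
\begin{equation}\label{eq:div}
\Div W\ge\frac\phi{2p}\,|\nabla p+\mu v\bt|^2+\frac1m\,\phi p|A|^2 .
\end{equation}
Moreover $W\cdot\eta=0$ and $|W-\phi\nabla p|=p|\nabla\phi|$.

Let $0\le\zeta\le1$ be a cutoff vanishing near the edge. Multiply \eqref{eq:div} by $\zeta^2\min\{1,(p/\eps-1)_+\}$ and integrate by parts. The term from the second factor is at most $2\int_{\{\eps<p<2\eps\}}\zeta^2|\nabla p||\nabla\phi|$, which tends to $0$ with $\eps$. So
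\[
\int_{\{p>0\}}\zeta^2\Big(\frac\phi{2p}|\nabla p+\mu v\bt|^2+\frac1m\phi p|A|^2\Big)\le2\int_{\{p>0\}}\zeta|\nabla\zeta||W| .
\]
Now $|W|\le\phi|\nabla p+\mu v\bt|+\mu\phi|v|+p|\nabla\phi|$. We absorb the first term by Young's inequality and use that $p$ is bounded. The result is
\[
\int_\Gamma\zeta^2\phi p|A|^2\le C\int_\Gamma\big(|\nabla\zeta|^2+|\nabla\zeta|(1+|\nabla\phi|)\big).
\]
For logarithmic cutoffs the right side tends to $0$. Hence $p|A|^2\equiv0$. Since $A\ne0$ on a dense set, $v$ is constant. This contradicts Step 3.
\end{proof}

\subsection{The compactness theorem}

\begin{theorem}\label{thm:compact}
Let the open sets $U_i$ increase to $U$, and let $g_i\to g$ locally smoothly. Suppose $V_i\in\sS(U_i,g_i)$ converge to a varifold $V$. Then $V\in\sS(U,g)$, and the singular set of $V$ satisfies (i)--(iii) of Theorem \ref{thm:main}. In particular, these bounds hold for every member of $\sS(U,g)$.
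\end{theorem}

\begin{proof}
Call any $V$ obtained in this way a \emph{limit varifold}. It is stationary and integral. By a diagonal argument, its tangent cones at $x$ are limit varifolds in $(T_x\Om,\delta)$.

\medskip
{\bf Step 1.} \emph{Points with a flat tangent cone.}

Let $R\subset\spt\|V\|$ be the relatively open set of points near which, for all large $i$, $V_i$ is a sum of minimal graphs over a fixed flat model, with bounded $C^{1,\alpha}$ norms. The limits of these graphs are ordered, hence disjoint or equal. So every point of $R$ is regular. The convergence is smooth away from $\bd^ER$, and therefore (S3) passes to $R\setminus\bd^ER$.

Suppose $T_x\Om$ is tame and some tangent cone at $x$ is a multiple of a flat model. Then $x\in R$. Otherwise a diagonal sequence of rescalings of the $V_i$ would contradict Theorem \ref{thm:sheet}.

\medskip
{\bf Step 2.} \emph{Classification of cones.}

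Let $\bC\ne0$ be a limit varifold that is a cone in $(\Om,\delta)$, with spine $Y$ of dimension $n-d$. Assume that $\Om$ is non-obtuse and $d\le6$, or that $\Om$ is a wedge and $d\le4$, or that $n=2$. We show by induction on $d$ that $\bC$ is a multiple of a flat model.

If $d\le1$, then $\bC$ is a book, and Theorem \ref{thm:sheet} applies. Let $d\ge2$. A tangent cone at $y\in\spt\|\bC\|\setminus Y$ is invariant along $Y+\R y$, so the inductive hypothesis applies to it. By Step 1, $\spt\|\bC\|\setminus Y$ is an FBMH that satisfies (S3) away from its edge. Each component $\Sigma$ is the product of $Y$ with the cone over a compact connected link of dimension $m=d-1$. Cutting off along $Y$ and separating the radial variable gives \eqref{eq:link}. So $A\equiv0$, by Proposition \ref{prop:link} if $m\ge2$ and by minimality if $m=1$.

Thus $\Sigma\subset\Om\cap e^\perp\subset D_e$ for some $e$. By Definition \ref{def:FBMH}, $\Sigma$ is open in the connected set $D_e\setminus Y$, and it is also closed there. Hence $\Sigma=D_e\setminus Y$, and $D_e$ is a flat model. Since $\dim Y\le n-2$, Lemma \ref{lem:flat}(i) shows that there is only one component.

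\medskip
{\bf Step 3.} \emph{Conclusion.}

By Steps 1 and 2 and \eqref{eq:strat}, the set $S'=\spt\|V\|\setminus R$ satisfies (i)--(iii). It contains the singular set. Outside the corner set, which is $(n-2)$-rectifiable, $S'$ is $\mH^{n-2}$-null. So Definition \ref{def:S} holds with $Z=S'\cup\bd^ER$.
\end{proof}

\subsection{Area minimizers}
At obtuse edges, the bound $n-2$ of \cite{EL} does not by itself place minimizers in $\sS$. The next lemma does so.

\begin{lemma}\label{lem:min}
Let $T$ be a relative $n$-cycle with no mass on $\bd\Om$ that is locally mass minimizing in $\Om\cap U$, relative to $\bd\Om$. Suppose its second variation is non-negative for all tangential fields with compact support in $U$. Then $|T|\in\sS(U,g)$.
\end{lemma}

\begin{proof}
Clearly $|T|$ is stationary. Locally, $T$ is a finite sum, without cancellation, of the boundaries in $\interior\Om$ of nested sets that minimize relative perimeter \cite[\S27, \S37]{Simon}. Consider one of them. The usual comparison argument shows that its blow-ups converge, with no loss of perimeter, to minimizers. So its tangent cones are minimizing boundaries of multiplicity one, with no mass on the boundary of the domain.

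In the interior and on the faces, the boundary is smooth and properly embedded outside a set of dimension at most $n-7$ \cite{Gr,Simon}. By \eqref{eq:strat}, every point of its support on an edge, outside a set of dimension at most $n-3$, has a tangent cone $\bC_0\times\R^{n-2}$. Here $\bC_0$ is minimizing in a wedge of $\R^3$.

The cone $\bC_0$ meets the edge only at $0$. Otherwise another blow-up gives a minimizing union of rays in a planar sector of angle less than $\pi$. Two adjacent rays can be shortened by cutting the corner between them. A single ray makes an acute angle with one side, and can be shortened by dropping a perpendicular to that side.

So the link of $\bC_0$ consists of geodesic arcs in a lune, which avoid the vertices and meet the sides orthogonally. Each has length less than $\pi$, so it joins the two different sides. It therefore lies in the plane spanned by $N_1$ and $N_2$. Thus the tangent cone is $|D_e|$ with $e\perp N_1,N_2$. By Theorem \ref{thm:EL}, the boundary is a properly embedded FBMH near the point.

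By the strong maximum principle, the nested boundaries are locally disjoint or equal wherever all are regular. Let $Z$ consist of the remaining points of $\spt T$, together with all points of $\spt T$ on two or more faces. Then (S1) and (S2) hold, and $\Sigma=\spt T\setminus Z$ is two-sided and properly embedded. Each field $\psi\nu$ with $\psi\in C_c^\infty(\Sigma)$ extends to a tangential field, and this gives (S3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:min}]
Apply Lemma \ref{lem:min} and Theorem \ref{thm:compact} in small balls. At a regular point the tangent cone has no mass on the boundary. So by Lemma \ref{lem:flat}(ii), $\nu$ is tangent to every face through the point.
\end{proof}

\section{Regularity of almost minimizing varifolds}\label{sec:minmax}

\subsection{Min-max varifolds and replacements}
We refer to \cite[Sections 3 and 4]{MW} for relative cycles, homotopy classes $\Pi$ of sweepouts, their widths $\mathbf L(\Pi)$, and almost minimizing varifolds with free boundary. If $M$ is not orientable we use $\mathbb Z_2$ coefficients, as usual. Lemma \ref{lem:min} still holds, since in a local model $T$ then bounds a single set. Write $\mathbb A_{s,t}(p)=\{x\in M:s<|x-p|<t\}$. We use only the following facts; see also Appendix \ref{app}.

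\begin{theorem}[{\cite[Lemma 3.8, Theorem 4.18, Corollary 4.19, Proposition 5.2]{MW}}]\label{thm:AP}
\leavevmode
\begin{itemize}
\item[(a)] Some class has positive width. For every class $\Pi$ there is a stationary varifold $V$ of mass $\mathbf L(\Pi)$ that is \emph{almost minimizing in annuli}: each $p\in M$ has a radius $r_p>0$ such that $V$ is almost minimizing in $\mathbb A_{s,t}(p)$ whenever $0<s<t<r_p$.
\item[(b)] Let $V$ be stationary in $M$ and almost minimizing in a relatively open set containing the compact set $K$. Then $V$ has a \emph{replacement} in $K$. This is a stationary varifold $V^*=\lim|T_i|$ with the same mass as $V$ and equal to $V$ outside $K$. The $T_i$ are relative cycles with no mass on $\bd M$, locally mass minimizing in the relative interior of $K$. Each $T_i$ has least mass among the cycles that agree with it outside $K$ and lie in some flat neighbourhood of it.
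\end{itemize}
\end{theorem}

The last property is Step 1 in the proof of \cite[Proposition 5.2]{MW}. It makes the second variation of $T_i$ non-negative. So by Lemma \ref{lem:min} and Theorem \ref{thm:compact}, if $K$ lies in a local model, then $V^*$ belongs to $\sS$ in the relative interior of $K$.

\subsection{The regularity theorem}

\begin{theorem}\label{thm:reg}
Let $V$ be stationary in $M$ and almost minimizing in annuli. Then $V$ belongs to $\sS$ in a neighbourhood of every point.
\end{theorem}

\begin{proof}
Fix $p\in M$. Let $O=\mathbb A_{s,t}(p)$, where $0<s<t<r_p$ are chosen so that $\overline O$ lies in a local model and $\|V\|(\overline O\setminus O)=0$. We first show that $V\in\sS(O)$. We may assume that $\spt\|V\|$ meets $O$.

Choose points $x_1,x_2,\ldots\in O\cap\spt\|V\|$ with the following property. For each stratum, the pairs $(x_j,\Theta(V,x_j))$ with $x_j$ in that stratum are dense among the pairs $(x,\Theta(V,x))$ with $x\in O\cap\spt\|V\|$ in that stratum. This is possible by separability.

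\medskip
{\bf Step 1.} \emph{Replacements away from finitely many points.}

For $N\ge1$ and small $\eps$, let $V_{N,\eps}$ be a replacement of $V$ in
\[
\overline O\setminus\big(B_\eps(x_1)\cup\dots\cup B_\eps(x_N)\big).
\]
Let $V_N$ be a subsequential limit as $\eps\to0$. It is stationary in $M$, has the mass of $V$, and equals $V$ outside $\overline O$. By Theorem \ref{thm:compact}, $V_N\in\sS(O\setminus\{x_1,\dots,x_N\})$. A stationary varifold has no atoms, so we may add these points to $Z$. Hence $V_N\in\sS(O)$.

Fix $j\le N$. Since $V_{N,\eps}=V$ near $x_j$, upper semicontinuity of density gives
\begin{equation}\label{eq:dens}
\Theta(V_N,x_j)\ge\Theta(V,x_j).
\end{equation}
We also have $x_j\in\spt\|V_N\|$, even if $\Theta(V,x_j)=0$. Indeed, for each small $r$, \eqref{eq:mono} shows that $\spt\|V_{N,\eps}\|$ meets $B_{2r}(x_j)\setminus B_r(x_j)$. For $\eps\ll r$ the varifold $V_{N,\eps}$ is integral near this annulus. By convergence of supports, $\spt\|V_N\|$ meets $\overline{B_{2r}(x_j)}$.

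\medskip
{\bf Step 2.} \emph{Comparison of densities.}

Let $V_\infty$ be a subsequential limit of the $V_N$. It too is stationary, has the mass of $V$, and equals $V$ outside $\overline O$. By Theorem \ref{thm:compact}, $V_\infty\in\sS(O)$. By convergence of supports, $\spt\|V_\infty\|$ contains every $x_j$, and hence contains $O\cap\spt\|V\|$.

Inequality \eqref{eq:dens} passes to $V_\infty$. The function $\Theta(V_\infty,\cdot)$ is upper semicontinuous on each stratum. So our choice of the $x_j$ gives $\Theta(V_\infty,x)\ge\Theta(V,x)$ for every $x\in O\cap\spt\|V\|$. Also $\Theta(V_\infty,x)>0$ at these points, since $V_\infty$ is integral in $O$. Therefore
\[
\lim_{r\to0}\frac{\|V\|(B_r(x))}{\|V_\infty\|(B_r(x))}\le1\qquad\text{for every }x\in O\cap\spt\|V\|,
\]
where the balls are taken in $\R^L$. The differentiation theorem for Radon measures yields $\|V\|\le\|V_\infty\|$ on $O$. On the other hand,
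\[
\|V_\infty\|(O)\le\|V_\infty\|(\overline O)=\|V\|(\overline O)=\|V\|(O).
\]
Thus $\|V\|=\|V_\infty\|$ on $O$.

\medskip
{\bf Step 3.} \emph{The tangent planes agree.}

Up to a null set, this measure is carried by the open faces of $M$ and the smooth part of $V_\infty$ in $\interior M$. Let $\Gamma$ be a small piece of either hypersurface, and let $d$ be the signed distance to $\Gamma$. Let $\varphi\ge0$ have small support, and let $\chi\in C_c^\infty(\R)$ equal $1$ near $0$. The field $\varphi\,d\,\chi(d/\eps)\nabla d$ vanishes on $\bd M$, so it is tangential. Letting $\eps\to0$ in the first variation formula gives
\[
\int_{\{x\in\Gamma\}}\varphi\,|\pr_P\nabla d|^2\,dV(x,P)=0 .
\]
So $P=T_x\Gamma$ for $V$-almost every $(x,P)$ with $x\in\Gamma$. The same holds for $V_\infty$. Hence $V=V_\infty$ in $O$, and $V\in\sS(O)$.

\medskip
Finally, let $s\to0$ through admissible radii. By Theorem \ref{thm:compact}, $V$ belongs to $\sS$ in a punctured ball about $p$. Adding $p$ to $Z$ completes the proof.
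\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:wedge}]
Let $\Pi$ have positive width, and take $V$ from Theorem \ref{thm:AP}(a). Let $\Sigma$ be its regular set. By Theorems \ref{thm:reg} and \ref{thm:compact}, $V$ is carried by $\Sigma$, and $S=\spt\|V\|\setminus\Sigma$ satisfies (i)--(iii). Each component of $\Sigma$ has constant integer multiplicity and is stationary by \eqref{eq:cap}. By \eqref{eq:quasi} its area is bounded below, so there are finitely many components. The $C^{2,\alpha}$ statement in the corollary is Theorem \ref{thm:C2}.
\end{proof}

\appendix
\section{The min-max construction}\label{app}

Theorem \ref{thm:AP} is stated in \cite{MW} for locally wedge-shaped manifolds. Its proof consists of Sections 3 and 4 there, together with Steps 1 and 2 of Proposition 5.2. These follow \cite{Pitts,LZ} and use no hypothesis on angles or dimension. The shape of $M$ enters only through the following properties.
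\begin{enumerate}
\item $M$ and $\bd M$ are compact Lipschitz neighbourhood retracts. This gives the compactness and isoperimetric lemmas \cite[Lemmas 3.1--3.5]{MW}.
\item The flow of a tangential field preserves $M$ and $\bd M$. This is used in \cite[Lemma 3.8 and Proposition 4.14]{MW}.
\item $M$ is bi-Lipschitz homeomorphic to a smooth manifold with boundary. This is used in \cite[Theorem 4.12]{MW}, where any bi-Lipschitz constant suffices.
\item Lemma \ref{lem:interp} below holds. This is the Claim in the proof of \cite[Theorem 3.9]{MW}.
\end{enumerate}
The remaining arguments cut and paste along Euclidean balls of $\R^L$.

For a locally polyhedral manifold, (1) and (2) follow from the local models. For (3), take a smooth inward vector field transversal to all faces. Mollifying the flow time from $\bd M$ gives a smooth level hypersurface transversal to the field. Reparametrizing the flow lines moves $\bd M$ onto this hypersurface.

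In \cite{MW}, property (4) is deduced from a smoothing of $M$ with bi-Lipschitz constant close to $1$. No such smoothing exists at an edge, since a wedge and a half-space have different volume densities. We therefore give a direct proof, valid for every locally polyhedral $M$. The subdivision is in the spirit of the width--volume estimates in \cite{Guth,CL}. Boundaries and masses of cycles are taken in $\interior M$, and $\mathcal F$ is the flat norm.

\begin{lemma}\label{lem:interp}
Let $W\subset\subset U$ be relatively open in $M$, and let $\lambda>0$. There is $\eps>0$ with the following property. Suppose $\sigma,\sigma'$ are relative cycles with $\spt(\sigma'-\sigma)\subset W$ and $\mathcal F(\sigma'-\sigma)<\eps$. Then there are relative cycles $\sigma=\tau_0,\dots,\tau_k=\sigma'$ such that
\[
\spt(\tau_j-\sigma)\subset U,\qquad\M(\tau_{j+1}-\tau_j)\le\lambda,\qquad\M(\tau_j)\le\max\{\M(\sigma),\M(\sigma')\}+\lambda .
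\]
\end{lemma}

\begin{proof}
By the isoperimetric lemma, $\sigma'=\sigma+\bd Q$ with $\M(Q)\le C\eps$. The multiplicity of $Q$ is constant on each component of $M\setminus\overline W$, and only finitely many components meet $M\setminus U$. So $\spt Q\subset U$ if $\eps$ is small.

Consider a step $\tau\to\tau+\bd R$. Say that a splitting $R=R_1+R_2$ has \emph{cost} $c$ if
\[
\M(\tau+\bd R_1)+\M(\tau+\bd R_2)\le\M(\tau)+\M(\tau+\bd R)+2c .
\]
Insert the lighter of the two cycles on the left. This replaces the step by two steps, with increments $\bd R_1$ and $\bd R_2$ in some order. The new cycle has mass at most $c$ more than the heavier endpoint. We start from $\sigma\to\sigma+\bd Q$ and split repeatedly.

First let $R_1$ be $R$ with its multiplicity truncated at one. By the coarea formula, there is no cancellation between $\bd R_1$ and $\bd R_2$. Since $|a+b_1|+|a+b_2|\le|a|+|a+b_1+b_2|$ whenever $b_1b_2\ge0$, this splitting has cost $0$. Finitely many such splittings break $Q$ into pieces of multiplicity one and a remainder whose boundary has mass at most $\lambda$.

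Now let $R$ be a piece of multiplicity one. Start with a cube of $\R^L$ containing $M$. Given a box with longest side $\ell$, cut that side by a hyperplane in its middle third, and split the part of $R$ in the box accordingly. The cost is at most the mass of the slice. The part of $R$ in the box has mass at most $C\min(\eps,\ell^{n+1})$, so we can choose a slice of mass at most $C\min(\eps/\ell,\ell^n)$.

Along any chain of nested boxes, $\ell$ shrinks by a factor of at least $3/2$ every $L$ generations. So the slices along the chain have total mass at most $C\eps^{n/(n+1)}$, which is less than $\lambda/2$ for small $\eps$. This gives the bound on $\M(\tau_j)$. The increment belonging to a box has mass at most $\|\bd R\|(\text{box})+\lambda/2$. Since $\|\bd R\|$ has no atoms, this is at most $\lambda$ for all boxes after finitely many generations.
\end{proof}

\end{document}
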